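\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{rem}{\begin{remark}\rm}{\end{remark}}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\II}{\mathrm{II}}
\def\endpf{\begin{flushright}$\square$\end{flushright}}

\begin{document}

\title[Spectral coordinates for systems of Jacobians]{Canonical spectral coordinates for
integrable systems of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

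\begin{abstract}
We prove that every integrable system whose Liouville tori are the Jacobians of a family of curves
of genus $g\ge 7$ admits canonical spectral coordinates. No Lax matrix, $R$-matrix or second Poisson
bracket is assumed. For non-hyperelliptic curves, the separation relations are of St\"ackel type if and
only if a magnetic $2$-form on the base vanishes, and in this case the curves are the hyperplane sections
of a fixed algebraic surface. As an application we prove, in all dimensions, Sawon's conjecture that
Lagrangian fibrations by compactified Jacobians of integral Gorenstein curves are Beauville-Mukai systems.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Intro}
The Liouville tori of many integrable systems are the Jacobians of a family of spectral curves
$C_h$ of genus $g$, labelled by the values $h=(h_1,\dots,h_g)$ of the Hamiltonians. A general point of the
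phase space is then described by $g$ points $(\la_i,\mu_i)$ of $C_h$, and in example after example the
symplectic form turns out to be
\begin{equation}\label{darboux}
\Omega=\sum_{i=1}^g d\mu_i\wedge d\la_i .
\end{equation}
Such {\em canonical spectral coordinates} were found by Flaschka and McLaughlin \cite{FMc76} for the
periodic KdV and Toda equations. Veselov and Novikov \cite{VN85} took \eqref{darboux} as the definition of
a class of Poisson brackets, Adams, Harnad and Hurtubise \cite{AHH93} proved it on coadjoint orbits of loop
algebras, and Sklyanin \cite{Sk95} based on it his method of separation of variables.

In bi-Hamiltonian geometry the same functions appear as Darboux-Nijenhuis coordinates, DN-coordinates from
now on, see \cite{FP03,HH08}. Falqui and Mencattini \cite{FM17} used this point of view to prove a formula of
Sklyanin for the spectral coordinates of the rational Calogero-Moser system. They found that Sklyanin's coordinates
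differ from the DN-coordinates by a translation along the Liouville fibres, which they called {\em magnetic}.
Their conjectural expression for this translation was confirmed by G\"orbe \cite{Go16}.

All these proofs use more than integrability, for instance an $R$-matrix or a second Poisson bracket.
Hurtubise \cite{Hu96} isolated the intrinsic condition behind them: the pull-back of $\Omega$ to the family
of curves under an Abel map should have {\em rank two}. He proved that the systems with this property are locally symmetric
products of symplectic surfaces, and that they include the main known examples. In his theory the rank
two condition is a hypothesis.

The same question has a global counterpart. The Jacobians of the curves of a complete linear system on a
K3 surface form the Beauville-Mukai system \cite{Mu84,Be91}. Sawon \cite{Sa15a} conjectured that, conversely, if the
compactified Jacobian of a flat family of integral Gorenstein curves over $\PP^g$ is a Lagrangian fibration,
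then it is a Beauville-Mukai system. For $g=2$ this is a theorem of Markushevich \cite{Ma96}. Sawon proved it
when the discriminant has degree greater than $4g+20$ \cite{Sa15a}, for non-hyperelliptic curves of genus $3$, $4$
and $5$, and in a hyperelliptic case of genus $3$ \cite{Sa15b}\footnote{When the general singular fibres are nodal, one
might also hope to verify the degree condition by combining \cite{Sa08} with the computation of the
Riemann-Roch polynomial in \cite{DHMV24}. Our argument is independent of these results.}.

The goal of the present paper is to show that spectral coordinates are a consequence of integrability alone, and
to determine how much geometry they carry. We obtain three results.
\begin{enumerate}
\item Every integrable system of Jacobians of genus $g\ge7$ has rank two, after a suitable magnetic
translation of the Abel map (Theorem \ref{thmA}). In smaller genus the same holds unless the curves are trigonal,
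and in genus $4$ there are counterexamples.
\item The translation defines a closed $2$-form $\beta$ on the base. For non-hyperelliptic curves, $\beta=0$ if
and only if the separation relations are affine in suitable Hamiltonians. In this case the curves are the
hyperplane sections of an algebraic surface, even if the system was only given over a small ball
(Theorem \ref{thmB}). This settles, for these systems, the problem of characterizing
St\"ackel separable foliations raised in \cite[Section 4]{FP03}.
\item Sawon's conjecture is true for all $g$ (Corollary \ref{sawon}). If the curves are not hyperelliptic,
they lie on a single K3 surface with no assumption at all on their degenerations (Theorem \ref{thmC}).
\end{enumerate}
Our tori are compact, so the rational Calogero-Moser system itself is not covered. It serves as
the model for the role of the magnetic translations.\\

\emph{Outline of the paper:} in Section 2 we shall review the local geometry of integrable systems of Jacobians and define
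the magnetic form. In Section 3 we shall compute the obstruction to the existence of spectral
coordinates, and show that it vanishes by using the equations of canonical curves. In Section 4 we shall
relate the magnetic form to a projective connection on the base, and deduce the criterion for St\"ackel separability.
Finally, Section 5 deals with compact phase spaces and closes with a few applications.

\section{Integrable systems of Jacobians and their local geometry}\label{S2}

All manifolds, maps and forms are holomorphic unless otherwise stated. Let $B$ be a connected manifold of dimension $g\ge2$, let
$f:\cC\to B$ be a family of smooth compact connected curves $C_b$ of genus $g$, and let $J\to B$ be the family of their Jacobians.

\begin{defi}
An {\em integrable system of Jacobians} is a symplectic manifold $(X,\Omega)$ with a proper submersion
$\pi:X\to B$ which has Lagrangian fibres and is a torsor under $J$.
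\end{defi}

We recall some standard facts, see \cite{DM96}. The Hamiltonian flows identify $J$ with the
quotient of $T^*B$ by a Lagrangian lattice. Hence $J$ has a symplectic form $\Omega_0$, whose pull-back
by the section defined by a $1$-form $\alpha$ is $d\alpha$. If $s,s':Y\to J$ and $y,y':Y\to X$ lie over the same map $Y\to B$, then
\begin{equation}\label{add}
(s+s')^*\Omega_0=s^*\Omega_0+s'^*\Omega_0,\qquad (y-y')^*\Omega_0=y^*\Omega-y'^*\Omega .
\end{equation}

Fix $b\in B$, and write $C=C_b$ and $K$ for its canonical bundle. The symplectic form gives an isomorphism
\begin{equation}\label{iso}
V:=T_bB\simeq H^0(C,K),\qquad u\mapsto\omega_u .
\end{equation}
Let $\rho:V\to H^1(C,K^{-1})=H^0(C,K^2)^*$ be the Kodaira-Spencer map. The derivative of the period matrix is, up to a constant,
\begin{equation}\label{cubic}
c(u,v,w)=\langle\rho(u),\omega_v\omega_w\rangle .
\end{equation}
Since the period matrix is the Hessian of a function of the action variables, $c$ is totally symmetric. It is called the
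{\em Donagi-Markman cubic}, and we regard it as a linear form on $\Sym^3V$.

As $K$ has no base points, the spaces $M_x=\{u\in V:\omega_u(x)=0\}$ form a vector bundle $M$ of rank $g-1$ on $C$:
\begin{equation}\label{kernel}
0\to M\to V\otimes\cO_C\to K\to0 .
\end{equation}

\subsection{Abel maps and magnetic terms}
By an {\em Abel map} we mean a map $a:\cC\to J$ of the form $a(x)=[x]-D(f(x))$, where $D$ is a local section of
$\Pic^1(\cC/B)$. We put $\Theta_a=a^*\Omega_0$. By \eqref{add}, translating $a$ by a $1$-form $\alpha$ adds to $\Theta_a$ the
magnetic term $d\alpha$. Here and below we do not distinguish a form on $B$ from its pull-back.

Let $h_1,\dots,h_g$ be coordinates on $B$ and let $z$ be a local function on $\cC$ which is a coordinate on the fibres.
Write $\omega_i=w_i(z,h)\,dz$ for the differential corresponding to $\partial_i=\partial/\partial h_i$. Then
\begin{equation}\label{local}
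\Theta_a=\theta\wedge dz+\gamma,\qquad \theta=\sum_iw_i\,dh_i,\qquad
\gamma=\sum_{i<k}\gamma_{ik}(z,h)\,dh_i\wedge dh_k .
\end{equation}
The covector $\theta_x$ has kernel $M_x$, and the $\theta_x$, $x\in C$, span $V^*$. It is clear from \eqref{local} that
\begin{equation}\label{ranktwo}
\Theta_a\text{ has rank two}\iff\theta\wedge\gamma=0\iff\gamma|_M=0 .
\end{equation}

\begin{defi}
The system {\em admits canonical spectral coordinates} if over a neighborhood of each point of $B$ there is an
Abel map $a$ such that $\Theta_a$ has rank two.
\end{defi}

This is the condition of \cite{Hu96}. We recall why it deserves the name.

\begin{prop}\label{sov}
Suppose that $\Theta=\Theta_a$ has rank two. Near each point of $\cC$ there are functions $\la$ and $\mu=F(\la,h)$,
with $\la$ a coordinate on the fibres, such that $\Theta=d\mu\wedge d\la$. Their values at $g$ general points of the
curve are local coordinates on $X$ which satisfy \eqref{darboux} and the separation relations $\mu_i=F(\la_i,h)$.
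\end{prop}
{\bf Proof.} The form $\Theta$ is closed and of constant rank two, so it is locally $d\mu\wedge d\la$. Its contraction with
$\partial/\partial z$ is not zero, so we may assume that $\la$ is a coordinate on the fibres. Let $\ell$ be a
local Lagrangian section of $X$. By the Jacobi inversion theorem, the map
$(x_1,\dots,x_g)\mapsto\ell+\sum_ia(x_i)$ from the $g$-fold fibre product of $\cC$ to $X$ is generically a local isomorphism.
By \eqref{add} it pulls $\Omega$ back to $\sum_ix_i^*\Theta$.
\endpf

For $g\ge3$, a $2$-form on $V$ whose wedge product with three independent covectors $\theta_x$ vanishes is zero.
Therefore the rank two form $\Theta$ is unique when it exists. The Abel map is then unique up to
translations by closed $1$-forms, which are the translations considered in \cite[Section 2.1]{FM17}.

There is also a distinguished form which always exists. Let $a_K(x)=(2g-2)[x]-K$, and put
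\begin{equation}\label{thetaK}
\Theta_K=\frac1{2g-2}\,a_K^*\Omega_0 .
\end{equation}
Locally $\Theta_K=\Theta_a$, for any $D$ with $(2g-2)D=K$. If $x_1,\dots,x_{2g-2}$ are local sections of $f$ which add up to a
canonical divisor, then $\sum_ja_K(x_j)=0$, so that
\begin{equation}\label{trace0}
\sum_jx_j^*\Theta_K=0 .
\end{equation}

\begin{defi}
If $g\ge3$ and the system admits canonical spectral coordinates, its {\em magnetic form} is the closed $2$-form
$\beta=\Theta_K-\Theta$ on $B$.
\end{defi}

\section{Existence of canonical spectral coordinates}\label{S3}

We call a curve trigonal if it is not hyperelliptic and is a triple cover of $\PP^1$. The main result of this section is the following.

\begin{theorem}\label{thmA}
Every integrable system of Jacobians of genus $g\ge7$ admits canonical spectral coordinates. The same holds for
$g\le6$ if the general curve of the family is not trigonal.
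\end{theorem}

We divide the proof into three lemmas. Let $I_k$ be the kernel of $\Sym^kV\to H^0(C,K^k)$. We shall use two classical
results on a non-hyperelliptic curve $C$, see \cite[Chapter III]{ACGH}. By {\em Noether's theorem} these maps are onto.
By {\em Petri's theorem} $I_3=V\cdot I_2$, unless $C$ is trigonal or a smooth plane quintic.
The first lemma identifies the obstruction to \eqref{ranktwo} with the restriction of the cubic \eqref{cubic} to $I_3$. The link between the
bundle $\Lambda^2M^\vee$ and the ideal of $C$ goes back to Green and Lazarsfeld \cite{GL85}.

\begin{lem}\label{obstruction}
Let $C=C_b$ be non-hyperelliptic and let $a$ be any Abel map. There is $\beta_b\in\Lambda^2V^*$ such that
$\theta\wedge(\gamma-\beta_b)=0$ along $C$ if and only if $c$ vanishes on $I_3$.
\end{lem}
{\bf Proof.} If $z'=z'(z,h)$ is another coordinate on the fibres, comparing the two expressions \eqref{local} gives
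\begin{equation}\label{change}
\gamma-\gamma'=\theta\wedge\sum_k\frac{\partial z'/\partial h_k}{\partial z'/\partial z}\,dh_k .
\end{equation}
So the restrictions $\gamma|_M$ define a global section $\delta$ of $\Lambda^2M^\vee$. From \eqref{kernel} we get the exact sequence
\[
0\to M^\vee\otimes K^{-1}\xrightarrow{\ \theta\wedge\ }\Lambda^2V^*\otimes\cO_C\to\Lambda^2M^\vee\to0 ,
\]
and $\beta_b$ exists if and only if the coboundary of $\delta$ in $H^1(M^\vee\otimes K^{-1})$ vanishes. The forms $\gamma$ are
local lifts of $\delta$, and the sum in \eqref{change}, tensored with $\partial/\partial z$, is the Kodaira-Spencer cocycle. Hence the
coboundary is, up to sign, the image of $\rho\in V^*\otimes H^1(K^{-1})$. By Serre duality it vanishes if and only if
the linear form $u\otimes q\mapsto\langle\rho(u),q\rangle$ vanishes on
\[
H^0(M\otimes K^2)=\ker\big(V\otimes H^0(K^2)\to H^0(K^3)\big).
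\]
By Noether's theorem, this kernel is the image of the space of those elements of $V\otimes\Sym^2V$ whose product lies in $I_3$.
Since $c$ is symmetric, the value of our linear form on such an element is the value of $c$ on the product.
\endpf

\begin{lem}\label{closed}
Let $g\ge4$, and suppose that $\beta_b$ as above exists for all $b$ in a dense subset of $B$. Then the system admits
canonical spectral coordinates.
\end{lem}
{\bf Proof.} Work near any point of $B$ with a fixed Abel map $a$. Choose three local sections $x_j$ of $f$ such that the $\theta_{x_j}$ are independent.
Restriction embeds $\Lambda^2T^*B$ as a subbundle of $\bigoplus_j\Lambda^2M_{x_j}^*$. The section defined by $\gamma$ lies in
this subbundle on a dense set, hence everywhere. Thus the $\beta_b$ are the values of a holomorphic $2$-form $\beta_a$, and by continuity
$\Theta=\Theta_a-\beta_a$ has rank two.

Differentiating $\Theta\wedge\Theta=0$ we get $\Theta\wedge d\beta_a=0$. Contracting with $\partial/\partial z$ we find
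$\theta_x\wedge d\beta_a=0$ for all $x$. A $3$-form whose wedge product with four independent covectors vanishes is zero, so locally $\beta_a=d\alpha$.
The translate of $a$ by $-\alpha$ is the required Abel map.
\endpf

It remains to treat the exceptions to Petri's theorem. The idea is that a family which consists of special curves imposes
additional quadratic conditions on $c$.

\begin{lem}\label{cliff}
Suppose that all the curves are trigonal of genus $g\ge7$, or that they are all plane quintics.
Then $c$ vanishes on $I_3$ for general $b$.
\end{lem}
{\bf Proof.} We use the standard description of these curves, see \cite{ACGH,Sc86}. The quadrics of $I_2$ generate the ideal of a
surface, which is a rational normal scroll or the Veronese surface. Let $R=\bigoplus_m R_m$ be its coordinate ring, so that $R_1=V$ and
$R_2=H^0(K^2)$. By \eqref{cubic} $c$ vanishes on $V\cdot I_2$, so it is a linear form on $R_3$. Call $Q\in R_2$ {\em conormal} if
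$\langle\rho(u),Q\rangle=0$ for all $u$. Then $c$ vanishes on $R_1\cdot Q$. It suffices to show that the image of $I_3$ in $R_3$ is spanned by such products.

Conormal elements are obtained as follows. If a map $\psi:C\to Y$ to a fixed manifold extends to the nearby curves of the family, then
$\rho(u)$ has zero image in $H^1(C,\psi^*T_Y)$. By duality,
\begin{equation}\label{conormal}
\text{the image of }H^0(C,K\otimes\psi^*\Omega^1_Y)\to H^0(C,K^2)\text{ consists of conormal elements.}
\end{equation}

In the trigonal case let the scroll have type $(e,e')$, where $e\le e'$, $e+e'=g-2$ and $3e\ge g-4$. Near a general $b$ the type is constant. In affine
coordinates $(t,z)$, where $t$ is the trigonal map,
\[
R_m=\Big\{\sum_{j=0}^mp_j(t)z^j\ :\ \deg p_j\le je+(m-j)e'\Big\}.
\]
The curve has an equation $P=\sum_{j=0}^3P_j(t)z^j=0$ with $\deg P_j\le je+(3-j)e'-(g-4)$. An element $Q\in R_m$ stands for
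$Q\,(dt/P_z)^m$, and the image of $I_3$ consists of the products of $P$ by the polynomials in $t$ of degree at most $g-4$.

{\em The case $e\ge2$.} Let $p,q,r\in\CC[t]$ have degrees at most $e-2$, $e'-2$ and $2$. By \eqref{conormal} for $\psi=t$, the
quadratic differential $(pz+q)\,dt^2/P_z$ is conormal. So the elements $qP_z$ and $p\,(zP_z-3P)$ of $R_2$ are conormal. Now
\[
3pqr\,P=(prz)\cdot qP_z-(qr)\cdot p\,(zP_z-3P),
\]
where $prz$ and $qr$ belong to $R_1$. The products $pqr$ span the polynomials of degree at most $e+e'-2=g-4$, as required.

{\em The remaining cases.} If $g\ge7$ and $e<2$, then $g=7$, $(e,e')=(1,4)$ and $P_3$ is a non-zero constant. This case and that of plane
quintics can be treated together. The curves are given by equations $P(x,y,z)=0$ of degree $2d+3$ in the smooth part $Y$ of the weighted plane
$\PP(1,1,d)$, with $d=3$ or $d=1$ respectively, and $K=\cO(d+1)$. The twisted $1$-forms
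\[
x\,dy-y\,dx,\qquad y\,dz-d\cdot z\,dy,\qquad d\cdot z\,dx-x\,dz
\]
restrict on $C$ to $P_z$, $P_x$ and $P_y$ times a common generator of $K(-d-1)$. By \eqref{conormal}, $P_x$, $P_y$ and $rP_z$ are conormal for
each form $r(x,y)$ of degree $d-1$. The image of $I_3$ consists of the products $pP$, where $p$ is a linear form if $d=1$, and a cubic form in $x,y$ if $d=3$.
Euler's identity
\[
(2d+3)\,pP=(xp)P_x+(yp)P_y+d\cdot zp\,P_z
\]
concludes the proof, because $xp,yp\in R_1$ and $zp$ is a sum of products of elements of $R_1$ by forms $r$.
\endpf

{\bf Proof of Theorem \ref{thmA}.} Suppose first that the general curve is not hyperelliptic. Then $g\ge5$, since non-hyperelliptic curves of genus
$3$ and $4$ are trigonal. The cubic $c$ vanishes on $V\cdot I_2$. By Petri's theorem and Lemma \ref{cliff} it vanishes on $I_3$ for general $b$, and
Lemmas \ref{obstruction} and \ref{closed} apply.

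Otherwise all the curves are hyperelliptic. Let $\iota$ be the involution and let $a$ be the Abel map based at a Weierstrass point. Then
$a\circ\iota=-a$, so $\iota^*\Theta_a=-\Theta_a$. We have $M_{\iota x}=M_x$, and the section $\delta=\gamma|_M$ satisfies
$\delta(\iota x)=-\delta(x)$. On the other hand, let $t:C\to\PP^1$ be the double cover. The bundle $M$ is the pull-back of the kernel $\cO(-1)^{g-1}$ of the
evaluation map of $\cO(g-1)$, so $\Lambda^2M^\vee$ is a sum of copies of $t^*\cO(2)$. Since $t_*\cO_C=\cO\oplus\cO(-g-1)$, all its sections come from $\PP^1$.
Thus $\delta$ is both odd and even. It vanishes, and \eqref{ranktwo} holds.
\endpf

\begin{rem}\label{genus4}
The theorem fails in genus $4$. Near the period matrix $\tau_0$ of a general curve of genus $4$ the Jacobian locus is a smooth hypersurface
$\mathcal S(\tau)=0$. Its conormal direction is the quadric $Q$ containing the canonical curve. As $I_3\ne V\cdot Q$, there is a cubic $c$ which vanishes on $V\cdot Q$
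and not on $I_3$. Let $\mathcal F_0(h)$ be a cubic polynomial with Hessian $\tau_0$ and third derivative $c$ at the origin. It solves
$\mathcal S(\operatorname{Hess}\mathcal F)=0$ to first order. With the Cauchy data of $\mathcal F_0$ on a non-characteristic hyperplane, the Cauchy-Kovalevskaya theorem gives an
exact solution $\mathcal F$ with the same $3$-jet. The quotient of $T^*B$ by the lattice spanned by the $dh_i$ and the $d(\partial_i\mathcal F)$ is an
integrable system of Jacobians. By Lemma \ref{obstruction} it has no canonical spectral coordinates.

The proof of Lemma \ref{cliff} also covers trigonal curves of genus $6$ and type $(2,2)$. We do not know what happens for trigonal curves of genus $5$, or of genus $6$ and type $(1,3)$.
\end{rem}

\section{The magnetic form and St\"ackel separability}\label{S4}

Suppose that $\Theta=\Theta_a$ has rank two, and write $\Theta=d\mu\wedge d\la$ with $\mu=F(\la,h)$. Subscripts $i,k$ on $F$ will denote derivatives in $h_i,h_k$, so that
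$\omega_i=F_i\,d\la$. The leaves of $\ker\Theta$ project isomorphically onto the hypersurfaces $F(\la_0,h)=\mu_0$ of $B$, which we also call
{\em leaves}. The leaf determined by $x\in C_b$ passes through $b$ and has tangent space $M_x$.

Following \cite{FP03}, we say that the spectral coordinates are of {\em St\"ackel type} if, for a suitable local choice of the Hamiltonians $h_i$, the
separation relation can be written as
\[
\varphi_0(\la,\mu)+\sum_{i=1}^g\varphi_i(\la,\mu)\,h_i=0 .
\]
In other words, the leaves are pieces of hyperplanes.

\begin{theorem}\label{thmB}
For an integrable system of Jacobians of non-hyperelliptic curves, the following conditions are equivalent:
\begin{enumerate}
\item[(1)] The form $\Theta_K$ has rank two. That is, the system admits canonical spectral coordinates and its magnetic form vanishes.
\item[(2)] The system admits canonical spectral coordinates of St\"ackel type.
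\item[(3)] Locally on $B$, there are an algebraic surface $S\subset\PP^g$ of degree $2g-2$ and an algebraic symplectic form on its smooth locus,
such that $\cC$ is an open part of the family of hyperplane sections of $S$ and $\Theta_K$ is the pull-back of this form.
\end{enumerate}
\end{theorem}

The surfaces in (3) are surfaces with canonical hyperplane sections, studied in \cite{Ep84}.
The proof relies on the second fundamental form of the leaves in the coordinates $h_i$. As their normal line is $V/M_x=K_x$, this is a section
\begin{equation}\label{II}
\II=\Big(\sum_{i,k}F_{ik}\,dh_i\,dh_k\Big)\Big|_M\otimes d\la\ \in H^0(C,\Sym^2M^\vee\otimes K).
\end{equation}
It does not change under projective transformations of the $h_i$. We shall study it by means of the exact sequence, derived from \eqref{kernel},
\begin{equation}\label{symseq}
0\to V^*\otimes\cO_C\to\Sym^2V^*\otimes K\to\Sym^2M^\vee\otimes K\to0 ,
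\end{equation}
in which $(\phi_i)$ is sent to $(\phi_i\omega_k+\phi_k\omega_i)$.
Moduli spaces of compact hypersurfaces with $H^1(\cO)=0$ carry natural projective connections \cite{MP97}. In our case $H^1(C,\cO_C)\ne0$, and the first lemma
shows that the resulting obstruction is the magnetic form.

\begin{lem}\label{proj}
Suppose that $g\ge3$ and that the system admits canonical spectral coordinates. Then $\II$ lifts to an element of
$\Sym^2V^*\otimes V=H^0(\Sym^2V^*\otimes K)$ if and only if $\beta$ vanishes at $b$.
\end{lem}
{\bf Proof.} The obstruction to the lifting is a class $\sigma\in V^*\otimes H^1(\cO_C)=V^*\otimes V^*$, which we compute. After a linear change of the $h_i$, we may assume that $\omega_1$ has simple
zeros $x_1,\dots,x_{2g-2}$. Away from them $\partial_1\notin M_x$, so $\II$ has a unique lift $(G_{ik})$ with $G_{1i}=0$ for all $i$. The $G_{ik}$ are meromorphic differentials on $C$.
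Near $x_j$ a second lift is $(F_{ik}\,d\la)$. So there are meromorphic functions $\phi_i$ near $x_j$ with
\begin{equation}\label{twolifts}
F_{ik}\,d\la-G_{ik}=\phi_i\omega_k+\phi_k\omega_i ,
\end{equation}
and $\sigma_{ik}=\sum_j\Res_{x_j}\phi_i\omega_k$. The residue theorem for $G_{ik}$ gives $\sigma_{ik}+\sigma_{ki}=0$.

The zeros $x_j$ extend to local sections of $f$, defined by $F_1(\la,h)=0$. Along them $d\la=-\sum_kF_{1k}\,dh_k/F_{1\la}$. Hence
\[
(x_j^*\Theta)(\partial_i,\partial_k)=\Res_{x_j}\frac{F_kF_{1i}-F_iF_{1k}}{F_1}\,d\la
=\Res_{x_j}(\phi_i\omega_k-\phi_k\omega_i),
\]
where we used $F_{1i}=\phi_1F_i+\phi_iF_1$, a special case of \eqref{twolifts}. Summing over $j$ and using \eqref{trace0}, we obtain
\[
2\sigma=\sum_jx_j^*\Theta=-(2g-2)\,\beta .
\]
\endpf

\begin{lem}\label{flat}
Suppose that the curves are not hyperelliptic and that the leaves are totally geodesic for a torsion-free connection on $B$. Then this connection is projectively flat.
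\end{lem}
{\bf Proof.} By Weyl's theorem, see \cite{Ea08}, a torsion-free connection in dimension $g\ge3$ is projectively flat if its curvature has at each point the form
\begin{equation}\label{weyl}
R_P(u,v)w=P(u,w)\,v-P(v,w)\,u+\big(P(u,v)-P(v,u)\big)\,w
\end{equation}
for some $P\in V^*\otimes V^*$.

Let $\mathbb S(V^*)$ be the space of trilinear forms on $V$ which are skew in the first two arguments and have zero cyclic sum. Its dimension is $g(g^2-1)/3$. The curvature $R$ belongs to
$\mathbb S(V^*)\otimes V=H^0(\mathbb S(V^*)\otimes K)$. Since the leaves are totally geodesic, $R(u,v)w\in M_x$ whenever $u,v,w\in M_x$. So $R$ is a section of
\[
\mathcal K=\ker\big(\mathbb S(V^*)\otimes K\to\mathbb S(M^\vee)\otimes K\big),
\]
a bundle of rank $g^2-g$.

The map $P\mapsto R_P$ sends $V^*\otimes V^*\otimes\cO_C$ to $\mathcal K$. Let $P$ be in its kernel at $x$. Taking $u,w\in M_x$ and $v\notin M_x$ in
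\eqref{weyl}, we see that $P$ vanishes on $M_x\times M_x$, so that $P=\theta\otimes\xi'+\xi\otimes\theta$. Substituting in \eqref{weyl} leaves the single condition
$(2\xi-\xi')\wedge\theta=0$. Thus the kernel consists of the tensors $2\theta\otimes\xi+\xi\otimes\theta$. Counting ranks, we get an exact sequence
\[
0\to V^*\otimes K^{-1}\to V^*\otimes V^*\otimes\cO_C\to\mathcal K\to0 .
\]
It remains to show that the first map is injective on $H^1$. An element of $V^*\otimes H^1(K^{-1})$ is a bilinear form $T(u;q)$ on $V\times H^0(K^2)$. It lies in the kernel if
\[
2\,T(v;\omega_u\omega_w)+T(u;\omega_v\omega_w)=0\qquad\text{for all }u,v,w .
\]
Exchanging $u$ and $v$ and eliminating, we get $T(u;\omega_v\omega_w)=0$. By Noether's theorem $T=0$.
\endpf

{\bf Proof of Theorem \ref{thmB}.} Assume (1). By Lemma \ref{proj} and \eqref{symseq}, at each $b$ the form $\II$ has a unique trace-free lift
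$(\Gamma_{ik}^l)$. It is determined by the values of $\II$ at finitely many points, so it is holomorphic in $b$, as in the proof of Lemma \ref{closed}. The form
$F_{ik}-\sum_l\Gamma_{ik}^lF_l$ vanishes on $M$. This says that the leaves are totally geodesic for the connection with Christoffel symbols $\Gamma^l_{ik}$.
By Lemma \ref{flat} there are local coordinates in which the geodesics are straight lines, and (2) follows.

Conversely, (2) gives $\II=0$, hence (1) by Lemma \ref{proj}. It is clear that (3) implies (1).

Finally, assume (1) and (2). Regard a neighborhood of $b$ as an open set in a projective space, and let $\varphi:\cC\to\PP^g$ be the map to the dual space which
sends $x$ to the hyperplane containing its leaf. On $C=C_b$ it is the canonical embedding into the hyperplane $b^\perp\subset\PP^g$.
The map $\varphi$ is constant along $\ker\Theta$. It is also transversal to $b^\perp$: if we move $x\in C$ over a direction $u\notin M_x$, its leaf moves off $b$ to first order.
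So $\varphi$ has rank two. It maps a neighborhood of $C$ onto a connected smooth analytic surface $S^\circ$, which meets $b^\perp$ transversally along $C$,
and $\Theta_K$ descends to a symplectic form on $S^\circ$.

Let $S$ be the Zariski closure of $S^\circ$. Filter the space of restrictions to $S^\circ$ of the forms of degree $m$ by the order of vanishing along $C$. The $j$-th quotient embeds in $H^0(C,K^{m-j})$.
So the Hilbert function of $S$ is at most
\[
\sum_{j=0}^mh^0(C,K^j)=(g-1)m^2+2 .
\]
Therefore $S$ is a surface of degree at most $2g-2$. Since $C$ has degree $2g-2$, it is the whole hyperplane section $S\cap b^\perp$, with multiplicity one, and $S=S^\circ$ near $C$.

The complement of $C$ in the normalization of $S$ is a normal affine surface, and the symplectic form is defined outside a compact subset of it.
By the Hartogs theorem it extends as a section of the reflexive canonical sheaf, and by GAGA it is algebraic. It has no zeros on the smooth locus, because every curve in $S$ meets $C$. This proves (3).
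\endpf

\section{Compact phase spaces}\label{S5}

We will now show that the conditions of Theorem \ref{thmB} are forced by global assumptions. In this section $X$ is a smooth quasi-projective variety with an algebraic
symplectic form, and $\pi:X\to\overline B$ is a surjective projective morphism to a smooth variety. We call $\pi$ a {\em fibration by Jacobians} if over a Zariski open set
$B\subset\overline B$ it is an integrable system of Jacobians, the family $\cC\to B$ and the action of $J$ being algebraic.

\begin{theorem}\label{thmC}
Let $\pi:X\to\PP^g$ be a fibration by Jacobians, with $g\ge2$.
\begin{enumerate}
\item[(1)] Suppose that, over an open set $B^\circ\subset\PP^g$ with complement of codimension at least two, $\cC$ extends to a flat projective family of integral Gorenstein curves, and that $X$
contains $\Pic^d(\cC/B^\circ)$ as an open subset over $B^\circ$, for some $d$. Then there are a K3 surface $S$, a complete linear system $|C|$ on it, and a linear isomorphism $\PP^g\simeq|C|$
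which identifies $\cC$ with the universal curve over a dense open set.
\item[(2)] Suppose only that the general curve is not hyperelliptic. Then there are a K3 surface $S$, a complete linear system $|C|$ on it, and a variety $B'$ with
generically finite dominant maps to $\PP^g$ and to $|C|$, over which $\cC$ and the universal curve become isomorphic.
\end{enumerate}
In both cases $\Theta_K$ is the pull-back of a symplectic form on $S$.
\end{theorem}

We start with two lemmas. Write $\Theta_K$ in the form \eqref{local}. By \eqref{change}, $(\theta\wedge\gamma)\otimes dz$ is a well defined holomorphic differential on each curve, with
values in $\Lambda^3V^*$. By \eqref{iso} it is a section $\Xi$ of $\Omega^3_B\otimes T_B$, and $\Xi=0$ if and only if $\Theta_K$ has rank two.

\begin{lem}\label{regular}
Let $\pi:X\to\overline B$ be a fibration by Jacobians.
\begin{enumerate}
\item[1.] The form $\Theta_K$ is holomorphic on any smooth model of $\cC$ which is proper over $\overline B$.
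\item[2.] If $h$ is a holomorphic function near a point of $\overline B$, then near this point $|dh(u)|\le\mathrm{const}\cdot\|\omega_u\|$ for all $u\in TB$, where $\|\cdot\|$ is the $L^2$-norm on the curve.
\item[3.] The tensor $\Xi$ extends holomorphically to $\overline B$.
\end{enumerate}
\end{lem}
{\bf Proof.} We use the standard facts that, for smooth varieties proper over $\overline B$, holomorphic forms pull back to holomorphic forms under rational maps, and that
a rational form is holomorphic if its pull-back under a dominant map is.

Let $Z\subset X$ be a multisection of degree $N$, and define a dominant rational map $\nu:X\dashrightarrow J$ by $\nu(y)=\sum_{y'\in Z\cap X_b}(y-y')$, where $b=\pi(y)$. By \eqref{add},
$\nu^*\Omega_0$ is $N\Omega$ minus the trace of $\Omega|_Z$, and this trace is a holomorphic form on $\overline B$. So $\Omega_0$ is holomorphic on the smooth models of $J$, and part 1 follows from \eqref{thetaK}.

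Fix a K\"ahler metric on $X$. Averaging its restriction to a smooth fibre over the translations gives a flat metric in the same cohomology class. Since $\pi$ is proper, the Hamiltonian
vector field $X_h$ is bounded for the K\"ahler metric, locally over $\overline B$. Being translation invariant, it is bounded for the flat metrics too. These are uniformly
equivalent to the flat metrics of the principal polarization, because both classes are locally constant on $B$. As $dh(u)=\pm\omega_u(X_h)$, where $\omega_u$ is viewed as a $1$-form on the Jacobian, we get part 2.

For part 3 we may assume $g\ge3$. Let $\eta$ be a local holomorphic $(g-3)$-form on $\overline B$, and define a vector field $u$ over $B$ by
$\eta\wedge\Xi=dh_1\wedge\dots\wedge dh_g\otimes u$. Then
\[
\eta\wedge\Theta_K\wedge\Theta_K=\pm2\,dh_1\wedge\dots\wedge dh_g\wedge\omega_u .
\]
By part 1 and Fubini's theorem, $\|\omega_u\|$ is locally square integrable on $\overline B$. By part 2 so are the components of $u$, which therefore extend holomorphically.
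\endpf

On any line of $\PP^g$, the bundle $\Omega^3\otimes T$ is a sum of line bundles of negative degree. So it has no sections, and we conclude that
\begin{equation}\label{compactranktwo}
\overline B=\PP^g\ \Longrightarrow\ \Theta_K\text{ has rank two.}
\end{equation}
For compactified Jacobians the rank two property was established by Sawon \cite{Sa15a}. His hypothesis on the discriminant serves to prove that the leaves are algebraic.

\begin{lem}\label{k3}
Let $S$ be a smooth projective surface with a non-zero holomorphic $2$-form. Let $C\subset S$ be a smooth curve of genus $g\ge2$, with $C^2=2g-2$, which moves in a
linear system of dimension $g$. Then the minimal model of $S$ is a K3 surface, and the linear system is the pull-back of a complete linear system on it.
\end{lem}
{\bf Proof.} By adjunction $K_S\cdot C=0$. Since $K_S$ is effective and $C$ is nef and big, the Hodge index theorem shows that $S$ has Kodaira dimension zero. Moreover $C$ misses the exceptional
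curves, which are components of $K_S$. As $p_g>0$, the minimal model is K3 or abelian. On it $h^0(\cO(C))$ is $g+1$ in the first case and $g-1$ in the second.
\endpf

{\bf Proof of Theorem \ref{thmC}, part (1).} We keep the notation $f:\cC\to B^\circ$ for the extended family, and write $K$ for its relative dualizing sheaf.
The map $\Pic^d\to B^\circ$ is smooth with Lagrangian fibres, so the symplectic form identifies the pull-back of $\Omega^1_{B^\circ}$ with the vertical tangent bundle, that is, with the pull-back of $R^1f_*\cO$.
This identification is constant along the general fibre, hence along all of them. Thus \eqref{iso} extends to an isomorphism $T_{B^\circ}\simeq f_*K$.
The dualizing sheaf of an integral Gorenstein curve of positive genus is generated by its sections. So the sequences \eqref{kernel} and \eqref{symseq} are defined on all of $\cC$.

By Lemma \ref{regular} and \eqref{compactranktwo}, $\Theta_K$ is holomorphic, of rank two and of the form \eqref{local} wherever $f$ is smooth. There we can consider
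the second fundamental form $\II$ of the leaves as hypersurfaces of $\PP^g$. The variety $\cC$ is Cohen-Macaulay, and $f$ is smooth outside a subset of codimension two.
Hence $\II$ extends to a global section of $\Sym^2M^\vee\otimes K$. The direct image of \eqref{symseq} is the exact sequence
\[
0\to\Omega^1\to\Sym^2\Omega^1\otimes T\to f_*(\Sym^2M^\vee\otimes K)\to\Omega^1\otimes\Omega^1
\]
on $B^\circ$, whose first map is split by the trace. Sections of vector bundles extend from $B^\circ$ to $\PP^g$, and $\Omega^1\otimes\Omega^1$ has none. The sequence
\[
0\to\Sym^2\Omega^1\to\cO(-2)^{\binom{g+2}2}\to\cO(-1)^{g+1}\to0
\]
gives $H^0(\Sym^2\Omega^1\otimes\cO(1))=H^1(\Sym^2\Omega^1)=0$. By the Euler sequence, $\Sym^2\Omega^1\otimes T$ has no sections either. We conclude that $\II=0$: the leaves are pieces of hyperplanes.

As in Section \ref{S4}, let $\varphi$ send $x\in\cC$ to the hyperplane through $f(x)$ with tangent space $M_x$. This is a morphism to the dual projective space. It is constant along $\ker\Theta_K$,
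and on $C_b$ it is the canonical map, whose image spans $b^\perp$. So the closure of its image is a non-degenerate surface $\overline S$. Let $\mathcal I\subset\PP^g\times\overline S$ be the incidence variety,
a $\PP^{g-1}$-bundle over $\overline S$. The map $(f,\varphi):\cC\to\mathcal I$ is dominant. It is birational if the general curve is not hyperelliptic, and otherwise it is generically the
quotient by the hyperelliptic involution.

Let $S\to\overline S$ be a smooth projective model of the algebraic closure of $\CC(\overline S)$ in $\CC(\cC)$. The form $\Theta_K$ is closed, and its kernel is tangent to the fibres of $\varphi$. So it is the pull-back of a
rational $2$-form on $S$, which is holomorphic by Lemma \ref{regular}. In the non-hyperelliptic case $S\to\overline S$ is birational. In the hyperelliptic case
$\Theta_K$ is odd under the involution, so it does not come from $\overline S$, and $S\to\overline S$ has degree two. In both cases $\cC$ is birational to $\mathcal I\times_{\overline S}S$.
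Thus the general $C_b$ is the pull-back to $S$ of the hyperplane $b^\perp$, and its self-intersection is $\deg\varphi^*\cO(1)|_{C_b}=2g-2$. Lemma \ref{k3} concludes the proof.
\endpf

{\bf Proof of Theorem \ref{thmC}, part (2).} We first show that the curves are not all isomorphic. Suppose that they are isomorphic to a curve $C$, so that the monodromy of the family lies in $\operatorname{Aut}C$.
Consider a general point of a divisor $h_1=0$ in $\PP^g\setminus B$, with local monodromy $\chi$ of order $m$. On the cover $h_1=s^m$ the family is trivial, and $\Theta_K$
extends holomorphically across $s=0$ by Lemma \ref{regular}. So the differentials $\omega_2,\dots,\omega_g$ have limits at $s=0$. These limits are invariant under $\chi$, and they are independent by part 2 of Lemma \ref{regular}.
Hence $C/\langle\chi\rangle$ has genus at least $g-1$. If $\chi\ne1$, the Riemann-Hurwitz formula shows that $C$ is an unramified double cover of a curve of genus $2$, and such a curve is hyperelliptic.
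So all local monodromies are trivial, and $\cC=C\times B$. But then the components of $u\mapsto\omega_u\in H^0(C,K)$ are non-zero holomorphic $1$-forms on $\PP^g$, which is absurd.

Next we recall Matsushita's theorem \cite{Mat05} that $R^i\pi_*\cO_X\simeq\Omega^i_{\PP^g}$ for a projective symplectic manifold with a Lagrangian fibration over $\PP^g$. It gives
$h^i(\cO_X)=1$ for even $i\le2g$ and $h^i(\cO_X)=0$ for odd $i$. It follows that $X$ is an irreducible symplectic manifold \cite{Sch22}.
By Bakker's theorem \cite{Ba22}, a Lagrangian fibration of such a manifold is either isotrivial or has a generically finite period map. So $\rho$ is injective for general $b$.

By \eqref{compactranktwo} and Theorem \ref{thmB}, near such a point $b$ the family $\cC$ is isomorphic to the family of hyperplane sections of a projective surface $\overline S\subset\PP^g$.
Consider the scheme of triples consisting of a point of $B$, a smooth hyperplane section of $\overline S$, and an isomorphism between the two curves. Both moduli maps
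are locally finite at the points under consideration, so this scheme has dimension at most $g$ there. Hence our local isomorphism fills an open subset of an irreducible component $B'$ of dimension $g$.

Over $B'$ we get a dominant morphism from the family of curves to $\overline S$. It pulls the $2$-form of $\overline S$ back to $\Theta_K$, because this holds on an open set.
By Lemma \ref{regular} this $2$-form is holomorphic on a resolution of $\overline S$, and Lemma \ref{k3} applies.
\endpf

\begin{rem}
We do not know whether part (2) holds for hyperelliptic curves with arbitrary degenerations. The proof of Lemma \ref{flat} breaks down for them, together with Noether's theorem.
\end{rem}

\subsection{A few applications}

\subsubsection{Lagrangian fibrations by compactified Jacobians.}
We can now prove the conjecture recalled in the Introduction.

\begin{cor}\label{sawon}
Let $\cC\to\PP^g$ be a flat projective family of integral Gorenstein curves of genus $g\ge2$. Suppose that its compactified Jacobian $X$ of degree $d$ is a symplectic manifold, and that
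$X\to\PP^g$ is a Lagrangian fibration. Then $\cC$ is the universal curve of a complete linear system on a smooth K3 surface. That is, $X$ is a Beauville-Mukai system.
\end{cor}
{\bf Proof.} The general fibre of $X$ is an abelian variety, so the general curve is smooth and Theorem \ref{thmC}(1) applies with $B^\circ=\PP^g$. For large $m$ the relative Hilbert scheme $\cC^{[m]}$ is smooth over the compactified Jacobian \cite{AK80}, whose local structure does not
depend on the degree. So $\cC^{[m]}$ is smooth. Near a subscheme made of a point $x$ and $m-1$ other distinct smooth points of the same curve, it is the product of a neighborhood of $x$ in $\cC$ with a polydisc.
Hence $\cC$ is smooth.

The morphism $(f,\varphi):\cC\to\mathcal I$ is finite. Let $S_0$ be the normalization of $\overline S$ in the function field of the K3 surface.
Then $\cC$ and $\mathcal I\times_{\overline S}S_0$ are both normal and finite over $\mathcal I$, with the same function field, so they are isomorphic. Thus $\cC$ is a projective bundle over $S_0$, and $S_0$ is smooth.
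Being a smooth birational contraction of the K3 surface, $S_0$ is the K3 surface itself.
\endpf

\subsubsection{Homogeneous systems.}
A scaling symmetry can replace compactness. Let $\pi:X\to\CC^g$ be a fibration by Jacobians of non-hyperelliptic curves of genus $g\ge7$. Suppose that $\CC^*$ acts on $X$, that the Hamiltonians $h_i$ have positive weights $d_i$, and that $\Omega$ has
weight $w<d_i+d_k$ for all $i\ne k$. The inequality is automatic for $w=1$, as in the case of Hitchin systems.

By Theorem \ref{thmA} the magnetic form is defined, and $\Xi=\sum_i(dh_i\wedge\beta)\otimes\partial_i$. By Lemma \ref{regular}, $\beta$ is holomorphic on $\CC^g$.
By the Torelli theorem the infinitesimal action lifts to the curves, so $\beta$ has weight $w$. There is no non-zero holomorphic $2$-form of this weight, and Theorem \ref{thmB} applies.
Thus {\em every such system is St\"ackel separable, and its curves are locally the hyperplane sections of a fixed projective surface}.

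\subsubsection{DN-coordinates.}
Finally we return to bi-Hamiltonian geometry. In the coordinates of Proposition \ref{sov}, the tensor
\[
N=\sum_{i=1}^g\la_i\Big(\frac{\partial}{\partial\la_i}\otimes d\la_i+\frac{\partial}{\partial\mu_i}\otimes d\mu_i\Big)
\]
defines an $\omega N$-structure having the $(\la_i,\mu_i)$ as DN-coordinates. By \cite[Theorem 3.1]{FP03}, the separation relations imply that the Hamiltonians are in involution for both its brackets.
Under the conditions of Theorem \ref{thmB} we may take for $\la$ any non-constant rational function on $S$. The second $2$-form is then $\sum_i\la(x_i)\,x_i^*\Theta_K$, so $N$ is
single-valued and meromorphic along the whole of the Liouville tori. In \cite{FP03,FM17} the spectral coordinates are derived from a given bi-Hamiltonian structure.
For the systems considered here, both are produced by the Liouville fibration.

\end{document}
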